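\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fN}{\mathfrak N}
\newcommand{\Mb}{\overline M}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\main}{\mathrm{main}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\vdim}{vdim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\divi}{div}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
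\textbf{\Large A local limit theorem for quantum periods}

\vspace{8mm}

\parbox{13cm}{\small
We prove that the non-zero coefficients of the regularized quantum period of
every smooth complex Fano variety of dimension $n$ are asymptotic to
$\gamma\,T^d d^{-n/2}$, as predicted by mirror symmetry. The first part of the
proof compares the spaces of stable maps through one or two general points with
a model that is independent of the degree. This bounds the contributions of
components of excess dimension. The second part obtains the exponent from the
quantum differential equation, and rules out oscillation by an inequality of
inclusion-exclusion type.

\vspace{6mm}
\hrule}
\end{center}

The quantum period is the basic invariant in the programme of classifying Fano
varieties by mirror symmetry \cite{CCGGK}. For a smooth complex Fano variety $X$
of dimension $n\ge1$ it is the series $\sum p_dt^d$ with $p_0=1$, $p_1=0$ and
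\[ p_d=\int_{[\Mb_{0,1}(X,d)]^\vir}\psi_1^{d-2}\,ev_1^*\pt , \]
where $d$ is the anticanonical degree. The numbers $c_d=d!\,p_d$ are the
coefficients of the regularized quantum period.

Mirror symmetry predicts how these numbers grow. One expects $c_d$ to be the
constant term of the $d$-th power of a Laurent polynomial in $n$ variables. If
this polynomial has non-negative coefficients, then $c_d/T^d$ is, for a suitable
$T$, the return probability of a centred random walk on a lattice of rank $n$.
By the local limit theorem it decays like $d^{-n/2}$. The growth of quantum
periods has been studied in the presence of such a mirror in \cite{GI},
\cite{GHIKLS} and \cite{LKH}. Coates, Kasprzyk and Veneziale \cite{CKV} derived
the same law from closed formulas for weighted projective spaces and for toric
varieties of Picard rank two.

For an arbitrary Fano variety neither a mirror nor a formula is available. The
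quantum differential equation shows that the $c_d$ grow at most exponentially.
Their positivity in degrees of free curves was obtained only recently, in
\cite{O} for pseudoindex at least two and by Wu \cite{W} for simple free curves
on any Fano variety. We prove the full asymptotic formula.

\begin{maintheorem}
Let $X$ be a smooth complex Fano variety of dimension $n\ge1$, and let $r$ be
the greatest common divisor of the degrees of the free rational curves on $X$.
Then $c_d=0$ unless $r$ divides $d$, and there are real numbers $\gamma,T>0$
such that
\[ c_d\sim\gamma\,T^d\,d^{-n/2}\qquad\text{as $d\to\infty$ through the
   multiples of $r$.} \]
\end{maintheorem}

Thus the law $\log c_d=Ad-\frac n2\log d+B+o(1)$ of \cite{CKV} holds for all
Fano manifolds. The number $T$ is the A-model conifold value, which is defined
in \cite{GHIKLS} as an upper limit. The theorem shows that even the ratios
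$c_{d+r}/c_d$ converge to $T^r$.

The numbers $c_d$ are one component of a sequence of cohomology classes $u_d$
that satisfies a linear recursion. Linear algebra forces the exponent $n/2$ once
the Poincar\'e pairings $(u_a,u_b)$ are known to be as large as the sizes of
$u_a$ and $u_b$ allow. These pairings are Gromov-Witten invariants with two
point conditions, so we need a lower bound for such invariants. The difficulty
is that two free curves may be joined by non-free ones. Such chains can move in
families of excess dimension on which the cotangent line classes do not vanish,
see example \ref{ex-bundle}. The positivity theorem for two-point descendants in
\cite{W} excludes this by a hypothesis, for instance that the pseudoindex is at
least $n/2$. We estimate these contributions instead. The steps are as follows:
\begin{itemize}
\item Section \ref{sec-pull} gives a uniform way to compare the virtual
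  pull-backs of a cycle and of a divisor in it.
\item In sections \ref{sec-model} and \ref{sec-virt} we restrict stable maps to
  a thickening of their components of small degree. This yields a stack that
  does not depend on $d$, in the spirit of the finite-dimensional models of arc
  spaces of Grinberg, Kazhdan and Drinfeld \cite{D}. Our invariants are then
  computed by finitely many cycles on this stack.
\item Section \ref{sec-est} shows that the possibly negative contributions are
  smaller than the positive ones by a factor of order $d$.
\item Section \ref{sec-ineq} contains the inequality that rules out
  oscillation. The theorem is proved in section \ref{sec-proof}.
\end{itemize}
Apart from standard facts on rational curves \cite{Ko}, we use intersection
theory on derived Artin stacks \cite{Kh} and Chen's theorem that the quantum
connection is of exponential type \cite{Ch}.


\section{Preliminaries}\label{sec-prelim}

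All degrees of curves are taken with respect to $-K_X$, and Chow groups have
rational coefficients. A line bundle and its first Chern class are denoted by
the same symbol. We write $x\lesssim y$ if $x$ is at most $y$ times a constant
that does not depend on the large degrees under consideration.

Fix $\kappa$ such that $H=-\kappa K_X$ is very ample and $T_X(H)$ is globally
generated. Fix a very general pair of points $q_1,q_2\in X$. Every non-constant
map $\PP^1\to X$ through one of them is free, and every such map through both is
very free. The degrees of free curves form a semigroup $S$, which contains all
large multiples of $r$ and does not contain $1$.

Let $M_d\subset\Mb_{0,2}(X,d)$ be the space of stable maps $(C,x_1,x_2,f)$ with
$f(x_1)=q_1$, and let $M'_d\subset M_d$ be defined by $f(x_2)=q_2$. Their
virtual dimensions are $d-1$ and $d-1-n$. The maps with irreducible domain are
unobstructed, and we denote their closures by $M_d^\main$ and $M_d'^{\,\main}$.

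The \emph{spine} of $C$ is the chain of components joining $x_1$ to $x_2$. The
connected components of the rest of $C$ are the \emph{tails}. A \emph{root} is a
component containing a marked point with prescribed image, so it is free or
contracted. Let $\Delta_j$ be the boundary divisor where a node of the spine has
degree $j$ on the side of $x_1$, and put $\Delta=\sum\Delta_j$. On $M_d$ we have
the relations \cite{LP}
\begin{equation}\label{eq-rel}
  \psi_1+\psi_2=\Delta,\qquad ev_2^*(-K_X)=d\,\psi_1-\sum_j(d-j)\,\Delta_j .
\end{equation}

Choose a coordinate $\zeta$ on the root through $x_1$ that is $0$ at $x_1$ and
$\infty$ at the point leading to $x_2$. Multiply the homogeneous coordinates of
$f$ on this root, in the embedding given by $H$, by $(1-\zeta/\zeta_i)^{\kappa
e_i}$ for each tail of degree $e_i$ attached at $\zeta_i$. The result is a
vector-valued polynomial $F=\sum F_i\zeta^i$, which we normalize by fixing
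$F_0$. If the root has degree $d_0$ and the tails on it have total degree $d_1$,
then $\deg F=\kappa(d_0+d_1)$. This is positive by stability. By Givental's
morphism from the graph space \cite{Gi}, the $F_i$ are regular sections of
$\psi_1^{\otimes i}$. Hence $F_1,\dots,F_{\kappa d}$ define a morphism $\phi_1$
from $M_d$ to a weighted projective stack, with $\phi_1^*\OO(1)=\psi_1$. In
particular $\psi_1$ is nef. On $M'_d$ there is a similar morphism $\phi_2$. We
write $\psi_i$ also for the classes $\OO(1)$ on the targets.

The following dimension count is the one used in \cite{O} and \cite{W}.

\begin{lemma}\label{dim}
\begin{enumerate}
\item[(i)] The stable maps with given $d_0$ and $d_1$ have an image under
  $\phi_1$ of dimension at most $d_0+d_1/2-1$.
\item[(ii)] For $d\ge1$ the number $p_d$ is the degree of
  $Z_d:=\phi_1(M_d^\main)$. It is positive if $d\in S$ and zero otherwise.
\end{enumerate}
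\end{lemma}

\begin{proof}
The parametrized roots through $q_1$ form a family of dimension $d_0$. Rational
curves of degree one sweep out a closed subset not containing $q_1$, so a tail
of degree one has finitely many possible positions on a given root. Every other
tail adds at most one parameter. Dividing by the scaling of $\zeta$ gives (i).

By the string equation $p_d=\int_{[M_d]^\vir}\psi_1^{d-1}$. The reducible maps
have an image of dimension less than $d-1$ by (i), and $\phi_1$ embeds the locus
of irreducible maps. This proves (ii).
\end{proof}

Lower bounds will come from B\'ezout's theorem. Let $Z'_j$ be the analogue of
$Z_j$ for the point $q_2$.

\begin{lemma}\label{bezout}
Let $W$ be an effective cycle with integer coefficients.
\begin{enumerate}
\item[(i)] If $W\subset\phi_1(M_d)$ has dimension $j-1+l$ and its support
  contains $Z_j$, then $p_j\le(\kappa d)^l\int_W\psi_1^{j-1+l}$.
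\item[(ii)] If $W\subset(\phi_1,\phi_2)(M'_d)$ has dimension $2j-2+l$ and its
  support contains $Z_j\times Z'_j$, then
  $p_j^2\le(\kappa d)^l\int_W(\psi_1\psi_2)^{j-1}(\psi_1+\psi_2)^l$.
\end{enumerate}
\end{lemma}

\begin{proof}
By lemma \ref{dim}, the locus in $\phi_1(M_d)$ where $F_i=0$ for all $i>\kappa
j$ has dimension at most $j-1$. On each component of $W$ of larger dimension we
can therefore find a non-zero coordinate of weight at most $\kappa d$ that
vanishes on $Z_j$. Replace the component by the divisor of this coordinate.
After $l$ steps we have an effective cycle of dimension $j-1$ containing $Z_j$,
and (i) follows. For (ii) use the coordinates of both factors.
\end{proof}

\begin{corollary}\label{shift}
For fixed $e\in S$ we have $c_j\lesssim c_{j+e}$.
\end{corollary}

\begin{proof}
To a general map in $M_j^\main$ attach a free curve of degree $e$ at $x_2$, and
move $x_2$ onto the new component. The result can be smoothed with $f(x_1)$
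fixed. Hence $Z_j\subset Z_{j+e}$, and lemma \ref{bezout} (i) applies.
\end{proof}

Let $V$ be the complex vector space of algebraic cycles on $X$ modulo numerical
equivalence, with its intersection pairing and some norm. Let $A$ be quantum
multiplication by $-K_X$, with all Novikov variables equal to $1$. Let $\delta$
be the operator that multiplies a $k$-cycle by $k$. Then $A$ is symmetric and
$\delta-\frac n2$ is antisymmetric. Define $u_m\in V$ by $u_0=\pt$ and
\[ (u_m,\alpha)=m!\int_{[M_{m+k}]^\vir}\psi_1^{m-1}\,ev_2^*\alpha
   \qquad\text{for $m\ge1$ and $\alpha\in A^k(X)$.} \]
We have $(u_m,1)=c_m$. The quantum differential equation (see \cite{Gi}) says
that
\begin{equation}\label{eq-qde}
  (1+\delta/m)\,u_m=A\,u_{m-1}.
\end{equation}
The splitting axiom and \eqref{eq-rel} give, for $a,b\ge1$,
\begin{equation}\label{eq-pair}
  (u_a,u_b)=a!\,b!\int_{[M'_{a+b+n}]^\vir}
     \psi_1^{a-1}\psi_2^{b-1}(\psi_1+\psi_2).
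\end{equation}


\section{Virtual pull-backs of effective cycles}\label{sec-pull}

We recall the following from \cite{Kh} and \cite{HKR}, where Artin stacks are
allowed to be higher stacks. A quasi-smooth morphism $g:M\to L$ of derived Artin
stacks has a normal bundle stack $\fN_g$ and a deformation space $D_g$ with a
function $\tau$. Its fibre over $\tau=0$ is $\fN_g$, and the complement is
$L\times\Gm$. Specialization and intersection with the zero section define a
Gysin map $g^!$. These maps are functorial, commute with base change and with
proper push-forward along morphisms of Deligne-Mumford type, and give the usual
virtual classes.

For an integral closed substack $\Gamma\subset L$, let $D(\Gamma)$ be the
closure of $\Gamma\times\Gm$ in $D_g$. Let $\fC(\Gamma)$ be the divisor of
$\tau$ on $D(\Gamma)$. It is an effective cycle in $\fN_g$. The group $\Gm$ acts
on $D_g$, scaling the fibres of $\fN_g$, and $\fC(\Gamma)$ is invariant. We
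denote its equivariant intersection with the zero section by
\[ g^!_\lambda[\Gamma]\in A_*(M)[\lambda], \]
and extend this notation linearly. For $\lambda=0$ it is $g^![\Gamma]$. The
space $D_g$ commutes with base change, and a factorization of $g$ through a
smooth morphism $L'\to L$ induces a smooth morphism of deformation spaces. So
$g^!_\lambda$ also commutes with proper push-forward, and it is unchanged if
$\Gamma$ is replaced by its inverse image in $L'$.

\begin{lemma}\label{positive}
Assume that $\fN_g$ receives a smooth surjective linear map from a vector bundle
$P$ on $M$ which is filtered by line bundles $\xi_i$. Then the equivariant
intersection of an invariant effective cycle in $\fN_g$ with the zero section is
a sum of effective cycles on $M$, each multiplied by a product of some of the
classes $\lambda+\xi_i$.
\end{lemma}

\begin{proof}
Pull the cycle back to $P$ and intersect it successively with the subbundles of
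the filtration. At each step an integral cycle either meets the next subbundle
properly, or lies in it and is multiplied by $\lambda+\xi_i$.
\end{proof}

The point of the next lemma is that its constant does not depend on $g$.

\begin{lemma}\label{divisor}
Let $\Gamma\subset L$ be integral and quasi-compact, and let $h\neq0$ be a
section of a line bundle $\Lambda$ on $\Gamma$. There is an integer $m$,
depending only on $\Gamma$ and $h$, such that for every $g$ we have in the
equivariant Chow group of $\fN_g$
\[ \fC(\divi h)=\Lambda\cdot\fC(\Gamma)+\lambda\,\fC'
   \qquad\text{for a cycle $\fC'$ with }0\le\fC'\le m\,\fC(\Gamma). \]
\end{lemma}

\begin{proof}
The divisor of $h$ on $D(\Gamma)$ is the sum of $D(\divi h)$ and an effective
cycle $\fC'$ supported on $\tau=0$. Intersecting it with the Cartier divisor
$\tau=0$, whose equivariant class is $-\lambda$, gives the formula.

To bound $\fC'$, take a resolution of an atlas of $\Gamma$ of finite type, and
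let $m$ be the largest multiplicity of $h$ at a point of this resolution.
Smooth-locally $g$ is a closed immersion followed by a smooth morphism.
Divisors of functions are compatible with proper birational push-forward. We may
therefore replace $D(\Gamma)$ by the normalization of
$\operatorname{Spec}R[\tau,\mathfrak a/\tau]$, where $R$ is smooth over the
resolution and $\mathfrak a\subset R$ is an ideal. It remains to show that
$v(h)\le m\,v(\tau)$ for the valuation $v$ of every component of $\tau=0$.

Let $\partial$ be a derivation of $R$. Then $\tau\partial$ preserves
$R[\tau,\mathfrak a/\tau]$ and kills $\tau$. In characteristic zero it therefore
preserves the normalization and the minimal primes of $(\tau)$ \cite{Se}. Hence
$v(\partial u)\ge v(u)-v(\tau)$ for all $u\in R$. Some derivative of $h$ of
order at most $m$ is a unit at the centre of $v$ in $\operatorname{Spec}R$, so
$0\ge v(h)-m\,v(\tau)$.
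\end{proof}


\section{The local model --- construction}\label{sec-model}

We treat two cases in parallel. The numbers $a$, $b$, $d$ are always large.
\begin{itemize}
\item[(I)] $M=M_d$ with $d\le a+n$. We put $\theta=\psi_1^{a-1}$,
  $\Psi=\psi_1$ and $\phi=\phi_1$.
\item[(II)] $M=M'_d$ with $d=a+b+n$. We put $\theta=\psi_1^{a-1}\psi_2^{b-1}$,
  $\Psi=\psi_1+\psi_2$ and $\phi=(\phi_1,\phi_2)$.
\end{itemize}
A \emph{test monomial} is a monomial divisible by $\theta$, in $\psi_1$ in case
(I) and in $\psi_1,\psi_2$ in case (II). Let $M^\circ\subset M$ be the open
substack where the non-root components have total degree at most $2n+2$, and
where in case (II) only the $\Delta_j$ with $a\le j\le a+n$ are met.

\begin{lemma}\label{bounded}
Test monomials vanish on all cycles in $\phi(M\setminus M^\circ)$.
\end{lemma}

\begin{proof}
Consider the general member of a subvariety of $M$ on which a test monomial does
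not vanish, and apply lemma \ref{dim} (i). In case (I) we get $d_0+d_1/2\ge
d-n$, hence $d-d_0\le2n$. In case (II) with two distinct roots we get
$d_0+d_1/2\ge a$ for the first root and $d'_0+d'_1/2\ge b$ for the second. This
gives $d-d_0-d'_0\le2n$ and the condition on the $\Delta_j$. If the two roots
coincide, then $\phi_2$ is determined by $\phi_1$. So $d-d_1/2-1\ge a+b-2$,
which means $d_1\le2n+2$.
\end{proof}

Test monomials can thus be integrated over classes on $M^\circ$, by taking
closures. These integrals are non-negative on effective cycles, and they depend
only on the push-forward to $\phi(M)\setminus\phi(M\setminus M^\circ)$. We give
$M^\circ$ its natural derived structure.

Let $\fM$ be the smooth stack of stable weighted two-pointed genus zero curves
\cite{Co} that satisfy the conditions defining $M^\circ$, the weights playing
the role of degrees. Let $\cC$ be its universal curve. The weights are
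determined by those of the non-root components and, in case (II), by the numbers
$j-a$ at the nodes of the spine. So $\fM$ is quasi-compact and does not depend
on $a$, $b$, $d$.

Let $R_e\subset\cC$ be the divisor formed by the unmarked subtrees of weight $e$
that are cut off by a node. Let $C_j^-$ and $C_j^+$ be the two parts of the
curve over $\Delta_j$, containing $x_1$ and $x_2$ respectively. Put
$D_t=\sum\kappa e\,R_e$. We define an ideal sheaf $\cI$ on $\cC$ as follows.
\begin{itemize}
\item[(I)] For an integer $k\ge1$, called the \emph{thickness}, let
  \[ \cI=\OO(-kD_t-kD_1),\qquad D_1=x_2+\sum_j(\kappa(d-j)+1)\,C_j^+ . \]
\item[(II)] Let $\cI=\OO(-D_t-D_1)+\OO(-D_t-D_2)$, where
  \[ D_1=\sum_j\kappa(a+n+1-j)\,C_j^+,\qquad D_2=\sum_j\kappa(j-a+1)\,C_j^- . \]
\end{itemize}
These ideals do not depend on $a$, $b$, $d$ either. If $D$ is the divisor of a
subtree cut off by a node, then $\OO(-D)$ has degree $1$ on the component just
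inside this node and degree $-1$ on the component just outside. Adding up, we
find:
\begin{itemize}
\item[$(*)$] $\cI$ is a sum of line bundles $\OO(-D)$ whose degree on each
  non-root component is at least $\kappa$ times its weight, and whose degree on
  the roots is at least $-N$ for a constant $N$.
\end{itemize}
By the choice of $\kappa$, the bundles $f^*T_X(-D)$ are then nef on the non-root
components.

Let $\Sigma\subset\cC$ be the closed substack defined by $\cI$. It is supported
on the non-root components, the nodes of the spine and, in case (I), the point
$x_2$. It is not flat over $\fM$, but it is proper and of finite Tor-amplitude.
For such a morphism the derived stack $\Map_\fM(\Sigma,X)$ is a higher Artin
stack, locally of finite type (\cite{HLP} theorem 5.1.1). Its relative tangent
complex is $R\Gamma(\Sigma,f^*T_X)$, where fibres of $\Sigma$ are taken in the
derived sense.

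\begin{definition}
The \emph{local model} $L$ is the open substack of $\Map_\fM(\Sigma,X)$ where
the degree of the map on each non-root component equals its weight. We denote by
$L^\main$ the closure of the part over irreducible curves, and by
$g:M^\circ\to L$ the restriction map. Replacing $\Sigma$ by $D_t$, we get in the
same way stacks $L_t\supset L_t^\main$, and a restriction map $\rho:L\to L_t$.
\end{definition}

The morphisms $g$, $\rho$ and $L_t\to\fM$ are quasi-smooth, because their
tangent complexes are the cohomology of connective complexes on curves. The
stacks $L$ and $L_t$ are of finite type. Indeed, stratify $\fM$ so that the
finitely many homotopy sheaves of the restriction of $\Sigma$ become flat. Over
a stratum, the Postnikov tower builds the mapping stack in finitely many
affine-linear steps from a space of classical maps of bounded degree. This also
shows that the stabilizers of $L$ relative to $\fM$ are unipotent.

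\begin{lemma}\label{poles}
Lemma \ref{positive} applies to $g$, with line bundles of the form $-l\psi_i$,
where $0\le l\le N$ and $x_i$ is a marked point with prescribed image.
\end{lemma}

\begin{proof}
Let $x$ be the sum of these marked points. It is disjoint from $\Sigma$, and the
tangent complex of $g$ is $R\Gamma(C,f^*T_X\otimes\cI(-x))$. The roots are free
or contracted, so by $(*)$ the bundles $f^*T_X(Nx-D)$ are nef on all components.
Hence $H^1(C,f^*T_X\otimes\cI(Nx))=0$. The obstructions are therefore generated
by the bundle $P$ of principal parts $H^0(f^*T_X(Nx)/f^*T_X(-x))$, which we
filter by the order of the pole.
\end{proof}

We also need to describe $g$ over the boundary. Let
$\fM'=\fM_0\times\fM_1\to\fM$ be a gluing morphism. Here $\fM_0$ parametrizes
the pieces $\cC_0$ that contain the roots, and $\fM_1$ parametrizes the
remaining pieces $\cC_1$, if any. We assume that $\cC_1$ and the gluing nodes
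lie in the support of $\Sigma$. Let $\Sigma_0\subset\cC_0$ be a Cartier divisor
with support $\Sigma\cap\cC_0$. Denote by $M_0$, $L_0$ and $L'$ the stacks of
maps to $X$ from $\cC_0$, from $\Sigma_0$, and from the glued subscheme
$\Sigma'=\Sigma_0\cup\cC_1$. Their degrees are prescribed by the weights, and
$M_0$ includes the point conditions.

\begin{lemma}\label{boundary}
The morphism $L'\to L_0$ is proper and of Deligne-Mumford type, and
$M^\circ\times_\fM\fM'=M_0\times_{L_0}L'$. If $\Sigma_0$ is sufficiently thick,
then the base change of $g$ to $\fM'$ factors through a smooth morphism
$L'\to L\times_\fM\fM'$. The same holds with $D_t$ and $L_t$ in place of
$\Sigma$ and $L$.
\end{lemma}

\begin{proof}
The stack $L'$ is the fibre product, over copies of $X$, of $L_0$ with the
spaces of stable maps from $\cC_1$. This gives the first sentence.

The formal completion of a noetherian scheme is the union of its classical
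infinitesimal neighbourhoods, also as a functor on derived schemes (\cite{GR}
section 6.8). The derived stack $\Sigma\times_\fM\fM'$ is quasi-compact with
finitely many homotopy sheaves. Its map to the glued curve therefore factors
through $\Sigma'$ if $\Sigma_0$ is sufficiently thick. This defines the
morphism. Its obstruction space is $H^1(\Sigma',f^*T_X\otimes\mathcal J)$, where
$\mathcal J$ is the fibre of $\OO_{\Sigma'}\to\OO_{\Sigma\times_\fM\fM'}$. The
complex $\mathcal J$ is connective, and $\pi_0\mathcal J$ is a quotient of the
pull-back of $\cI$. So the obstruction space is a quotient of a sum of groups
$H^1(\Sigma',f^*T_X(-D))$. These vanish, since $f^*T_X(-D)$ is nef on the
one-dimensional components of $\Sigma'$.
\end{proof}

Consequently, for a class on $L\times_\fM\fM'$, we can compute the push-forward
to $M_0$ of its virtual pull-back as follows: pull it back to $L'$, push it
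forward to $L_0$, and take the virtual pull-back along $M_0\to L_0$. For cycles
this also holds equivariantly.


\section{The local model --- the virtual class}\label{sec-virt}

A tail attached to a root can move along a curve of large degree, so cycles with
such tails would be too large for our estimates. We now show that they are not
needed. An integral closed substack of $L$ is called \emph{clean} if its general
curve has no tails attached to a root. In case (I) we use thickness one.

\begin{proposition}\label{decomp}
Let $\alpha\in A^*(X)$ in case (I), and $\alpha=1$ in case (II). There is a
finite linear combination $\Xi$ of clean substacks of $L$, with coefficients
that are polynomials in the classes $\psi_i$ occurring in $\Psi$, such that
\[ \int_{[M]^\vir}\theta'\,ev_2^*\alpha=\int\theta'\,g^!\Xi \]
for all $a,b,d$ and all test monomials $\theta'$. In case (II), $\Xi$ is the sum
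of $[L^\main]$ and terms lying over $\Delta$, and the components of the divisor
$\Delta\cdot L^\main$ are clean.
\end{proposition}

\begin{proof}
By functoriality $[M^\circ]^\vir=g^!\rho^![L_t]^\vir$. We simplify this in three
steps.

\smallskip
\underline{Step 1: $[L_t]^\vir$ can be replaced by $[L_t^\main]$.} We show that
the other components have too small an image when their tails are forgotten.
Gathmann discards components of excess dimension in this way for blow-ups of
$\PP^r$ (\cite{Ga} section 5).

Decompose $[L_t]^\vir$ according to the components of the cone of $L_t\to\fM$.
This morphism is an isomorphism over the curves without tails, so exactly one
component meets that locus, and it contributes $[L_t^\main]$. The general curve
of any other component has tails, say of degrees $e_1,\dots,e_l$ with $l\ge1$.
Let $\fM'\to\fM$ be the finite morphism that glues these tails to the rest of
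the curve. The contribution of the component is the push-forward of a class on
$L_t\times_\fM\fM'$ whose dimension exceeds the virtual one by $l$. Its
pull-back to the stack $L'$ of lemma \ref{boundary} has dimension
\[ \vdim L'+l=\vdim L_0+\sum_i(e_i-2)+l=\vdim L_0+\sum_i(e_i-1). \]
The image of its support in $L_0$ lies in the closure of the open set where
$\cC_0$ is a chain. This open set parametrizes jets at the $l$ attaching points
and is smooth of dimension $\vdim L_0$. If all $e_i$ are equal to $1$, the image
is nowhere dense in it, because curves of degree one do not cover $X$. So in
every case the push-forward vanishes, already as a class on the image of $L'$.
Since $\phi$ and $ev_2$ factor through the corresponding substack of $M_0$, the
contribution to the integral is zero.

\smallskip
\underline{Step 2: A product structure.} Let $L^\flat=\rho^{-1}(L_t^\main)$, and
fix a curve in $\fM$. Over an \'etale neighbourhood of it, $\Sigma$ is the
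disjoint union of the part $\Sigma^{\rm far}$ coming from the tails attached to
the roots and the rest $\Sigma^{\rm near}$. The deformations of the curve split
accordingly. Smooth-locally they form the product of the deformations of the
curve with these tails contracted and of the deformations of the parametrized
roots with their tails. The stacks $\Sigma^{\rm near}$ and $\Sigma^{\rm far}$
are pulled back from the two factors.

Let $U$ be the base change of $L^\flat$ to this neighbourhood. We get an \'etale
map $\sigma:U\to L^\flat$, and a second map $\sigma':U\to L^\flat$ that forgets
$\Sigma^{\rm far}$. They agree on the open set $U^\circ$ where $\Sigma^{\rm
far}$ is empty. Smooth-locally $\sigma'$ is the projection from a product. By
the definition of $L_t^\main$, its fibre is reduced and $U^\circ$ is dense in
it.

Call an object over $L^\flat$ (a stack, a sheaf or a cycle) \emph{tail-invariant}
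if, for every such $U$, the identification of its pull-backs by $\sigma$ and
$\sigma'$ over $U^\circ$ extends to $U$. The complex $\OO(-D_t)/\cI$ is
supported on $\Sigma^{\rm near}$. So $\fN_\rho$ and the cone $\fC(L_t^\main)$ in
it are tail-invariant. So are $\psi_i$, $\OO(\Delta)$, and in case (I) all
bundles pulled back by $ev_2$. The description of $\sigma'$ gives three rules.
\begin{enumerate}
\item[(a)] Constructions that commute with base change along $\sigma$ and
  $\sigma'$, such as closures, blow-ups and flag bundles, preserve
  tail-invariance.
\item[(b)] The irreducible components of a tail-invariant stack are
  tail-invariant, and their general curves have no tails on the roots. Indeed,
  every component of a pull-back by $\sigma'$ meets $U^\circ$.
\item[(c)] The divisor of a rational section of a tail-invariant line bundle on
  an integral tail-invariant stack is tail-invariant. Indeed, the two pull-backs
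  of the section agree on a dense open set.
\end{enumerate}

\underline{Step 3: Intersection with the zero section.} Let $\fC'$ be a
component of $\fC(L_t^\main)$. Let $Y$ be the blow-up of its image in $L^\flat$
that makes the obstruction sheaf of $\rho$ locally free modulo torsion, and let
$Q$ be this locally free quotient. The map $\fN_\rho|_Y\to Q$ is smooth with
irreducible fibres, and over a dense open subset of $Y$ it is bijective on
points. So the strict transform of $\fC'$ is the inverse image of a cone
$C'\subset Q$. Its intersection with the zero section is the push-forward of the
top Chern class of the universal quotient bundle on $\PP(C'\oplus1)$. The class
$\alpha$ is a polynomial in Chern classes too. By the splitting principle,
$ev_2^*\alpha\cdot\rho^![L_t^\main]$ is therefore a combination of push-forwards
of products of tail-invariant line bundles on integral tail-invariant stacks
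$Y'$ that are projective over $L^\flat$.

By (b), each root of the general curve of $Y'$ has only two special points. The
other components are stable as maps. So the identity component of the generic
stabilizer of $Y'$ is an extension of a torus of rotations of the roots by a
unipotent group. The characters of this torus are generated by the $\psi_i$.
Hence a positive power of any line bundle on $Y'$, twisted by suitable powers of
the $\psi_i$, has trivial action of the generic stabilizer. As $Y'$ is
generically a gerbe over an algebraic space (\cite{T} corollary 2.5), this twist
has a non-zero rational section. By (b) and (c) its divisor consists of integral
tail-invariant stacks. We apply this to one line bundle after the other and push
forward to $L$. The result is the combination $\Xi$.

In case (II), $\rho$ is an isomorphism away from $\Delta$. So one component of
the cone contributes $[L^\main]$, and all others lie over $\Delta$. The last
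assertion follows from (b) and (c).
\end{proof}


\section{Estimates for the invariants}\label{sec-est}

Put $\bar c_a=\max(c_a,\dots,c_{a+n})$. We assume from now on that $d\ge a$ in
case (I), and that $|a-b|$ is bounded in case (II). Formulas are written for
case (II); in case (I) all factors belonging to the second root are omitted.

Fix an integral closed substack $\Gamma\subset L$. For a test monomial
$\theta'=\psi_1^{a'-1}\psi_2^{b'-1}$ whose degree is the dimension of
$g^![\Gamma]$, substitute $\lambda=\mu\Psi$ and define
\[ I_\Gamma(\mu)=a'!\,b'!\int\theta'\,g^!_{\mu\Psi}[\Gamma]. \]
We have $\mu\Psi-l\psi_i=(\mu-N)\Psi+(N\Psi-l\psi_i)$. So by lemmas
\ref{positive} and \ref{poles}, $I_\Gamma$ is a polynomial in $\mu-N$ with
non-negative coefficients. The same holds for any invariant effective cycle in
place of $\fC(\Gamma)$. We want to know the value at $\mu=0$, and we control it
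by the value at $\mu=d$.

\begin{proposition}\label{estimate}
Let $\Gamma$ be clean, and in case (II) assume that it lies over $\Delta$. Then
\[ 0\le I_\Gamma(N)\lesssim\bar c_a\bar c_b\qquad\text{and}\qquad
   |I_\Gamma(0)-I_\Gamma(N)|\lesssim\bar c_a\bar c_b/d . \]
\end{proposition}

\begin{proof}
The positivity of the coefficients gives $0\le I_\Gamma(N)\le I_\Gamma(d)$ and
$|I_\Gamma(0)-I_\Gamma(N)|\le\frac N{d-N}I_\Gamma(d)$ for $d\ge2N$. So it
suffices to prove that $I_\Gamma(d)\lesssim\bar c_a\bar c_b$.

Let $j$ and $j'$ be the degrees of the roots of the general curve of $\Gamma$.
We have $j\le a+n$ and $j'\le b+n$. Apply lemma \ref{boundary} to the morphism
that glues these roots to the rest of the curve. As $\Gamma$ is clean, $M_0$ is
open in $M_j\times M_{j'}$, where the second factor is based at $q_2$. Test
monomials vanish on its complement, as in lemma \ref{bounded}. We can take $L_0$
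to be open in a product of two models of type (I) of some large thickness $k$.
By the remark after lemma \ref{boundary}, we may replace $\Gamma$ by an integral
closed substack of this product that meets the locus of irreducible curves. We
keep the letter $g$ for the product of the two restriction maps. Lemma
\ref{poles} holds for it, with a larger constant.

The locus of irreducible curves in the product is $[J\times J/\Gm^2]$, where $J$
is the space of $(k-1)$-jets in $X$. Since $J$ is affine over $X$, invariant
closed subsets of $J\times J$ are cut out by semi-invariant sections of powers
of $H\boxtimes H$. So there is a chain of integral substacks
\[ L^\main\times L^\main=\Gamma_0\supset\Gamma_1\supset\dots\supset
   \Gamma_l=\Gamma, \]
where $\Gamma_{i+1}$ is the closure of a component of the divisor of such a
section $h_i$ on $\Gamma_i$.

The section $h_i$ is defined wherever the spines are irreducible. To extend it,
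consider on each factor the line bundle $ev_2^*H\otimes\OO(\sum_s\kappa(j-s)
\Delta_s)$, with $j'$ in place of $j$ on the second factor. It does not depend
on $j$. A general section of $H$ gives a section of it that vanishes along
$\Delta$. Multiplying $h_i$ by a high power of these two sections, we get a
non-zero regular section of a line bundle $\Lambda_i$ on $\Gamma_i$, whose
divisor contains $\Gamma_{i+1}$. By \eqref{eq-rel} we have
$g^*\Lambda_i=w_1\psi_1+w_2\psi_2$ with $w_1,w_2\lesssim d$. Lemma
\ref{divisor} and positivity now give
\[ \int\theta'\,\Psi^{l-i-1}\,g^!_{d\Psi}[\Gamma_{i+1}]\lesssim
   d\int\theta'\,\Psi^{l-i}\,g^!_{d\Psi}[\Gamma_i]. \]

It remains to evaluate $\int\theta'\Psi^l\,g^!_{d\Psi}[\Gamma_0]$. Here
$\theta'\Psi^l$ has degree $j+j'-2$, so $l=(j-a')+(j'-b')$. By lemma \ref{dim}
the image of $\phi_1\times\phi_2$ has dimension at most $j+j'-2$, and that of
the reducible maps has smaller dimension. So the terms divisible by $\lambda$
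contribute nothing, and $g^![\Gamma_0]$ can be replaced by
$[M_j^\main\times M_{j'}^\main]$. The integral is thus at most $2^lp_jp_{j'}$,
and it vanishes unless $j\ge a'$ and $j'\ge b'$. If it does not vanish, we
conclude that
\[ I_\Gamma(d)\lesssim a'!\,b'!\,d^l\,p_jp_{j'}\lesssim c_jc_{j'}
   \le\bar c_a\bar c_b. \qedhere \]
\end{proof}

The first consequence is that $c_d$ controls the whole vector $u_d$.

\begin{corollary}\label{upper}
For each fixed $i\in\mathbb Z$ and all large multiples $j$ of $r$ we have
$\|u_{j+i}\|\lesssim c_j$. In particular $c_{j+i}\lesssim c_j$.
\end{corollary}

\begin{proof}
Apply propositions \ref{decomp} and \ref{estimate} in case (I) to a basis of
$V$. This gives $\|u_a\|\lesssim\bar c_a$. Now take $a=j-e$, where $e\ge|i|$ is
fixed and so large that all multiples of $r$ in $[e-n,e]$ lie in $S$. Then
$\|u_{j+i}\|\lesssim\|u_a\|$ by \eqref{eq-qde}, and $\bar c_a\lesssim c_j$ by
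corollary \ref{shift}.
\end{proof}

We can now prove the lower bound announced in the introduction.

\begin{proposition}\label{lower}
For every large multiple $j$ of $r$ there are $a,b\ge j$, with $a-j$ and $b-j$
bounded, such that $c_j^2\lesssim(u_a,u_b)$.
\end{proposition}

\begin{proof}
Since $X$ is rationally connected, any two distinct points are the images of $0$
and $\infty$ under a very free map (\cite{Ko} IV.3.9 and V.2.13). For a given
degree this is an open condition on the two points, so finitely many degrees
suffice. Passing to multiple covers, we find a single degree $e$ that works for
all pairs. Put $d=2j+e$.

Take general maps in $M_j^\main$ and in its analogue for $q_2$, and join their
second marked points by a very free curve of degree $e$. The resulting chain
satisfies $H^1(C,f^*T_X(-x_1-x_2))=0$, so it lies in
$\Delta\cap M_d'^{\,\main}$. Hence $\phi(\Delta\cap M_d'^{\,\main})$ contains
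$Z_j\times Z'_j$.

The map $\phi$ is birational on $M_d'^{\,\main}$, and
$\OO(\Delta)=\phi^*\OO(1,1)$. So the equation of $\Delta$ descends to the
normalization of the image. It follows that $\phi(\Delta\cap M_d'^{\,\main})$
has pure codimension one in the image, and is the support of the cycle
$W=\phi_*(\Delta\cdot M_d'^{\,\main})$. We apply lemma \ref{bezout} (ii) to $W$
with $l=e-n$, and expand $\Psi^l$. This yields $a,b\ge j$ with $a+b+n=d$ and
\begin{equation}\label{eq-main}
  c_j^2\lesssim a!\,b!\int_{M_d'^{\,\main}}\theta\,\Psi .
\end{equation}

By \eqref{eq-pair} and proposition \ref{decomp} we have
$(u_a,u_b)=a!\,b!\int\theta\,\Psi\,g^!\Xi$. The terms of $\Xi$ lying over
$\Delta$ are integrated here against test monomials with $a'+b'>a+b$. By
proposition \ref{estimate} and corollary \ref{upper} they contribute
$O(c_j^2/j)$.

For the remaining term put $\Gamma=\Delta\cdot L^\main$. This is an effective
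cycle with clean components, and $\Psi\,g^![L^\main]=g^![\Gamma]$. Proposition
\ref{estimate}, with the test monomial $\theta$, gives
\[ (u_a,u_b)=I_\Gamma(0)+O(c_j^2/j)=I_\Gamma(N)+O(c_j^2/j). \]
Finally, we have
\[ I_\Gamma(N)\ge a!\,b!\int\theta\,\Psi\,g^!_{N\Psi}[L^\main]
   \ge a!\,b!\int_{M_d'^{\,\main}}\theta\,\Psi . \]
The first inequality follows from lemma \ref{divisor}, applied to the equation
of $\Delta$. For the second, note that $g$ is smooth at the irreducible maps. So
the restriction of $\fN_g$ to $M_d'^{\,\main}$ is part of the cycle
$\fC(L^\main)$, and the rest of this cycle contributes non-negatively. Together
with \eqref{eq-main} this proves the proposition.
\end{proof}


\section{An inclusion-exclusion inequality}\label{sec-ineq}

The estimates so far still allow $c_d$ to oscillate by a bounded factor. To
exclude this we impose conditions at $k$ points of the curve, each of which can
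also be satisfied by a bubble of degree $e$. The number of solutions without
bubbles is non-negative, and we compute it up to a small error.

\begin{proposition}\label{inclexcl}
Fix $e\in S$ and $k\ge1$. Then for large $d$
\[ \sum_{i=0}^k(-1)^i\binom ki(d-e+1)^{e(k-i)}\,p_e^i\,p_{d-ie}
   \ge-O(d^{ke-1}p_d). \]
\end{proposition}

\begin{proof}
Let $Y\subset\Mb_{0,d+2}(X,d)$ be the closure of the locus of maps $\PP^1\to X$
with marked points $(x_1,w_0,\dots,w_d)=(\infty,0,\dots,d)$ and $f(x_1)=q_1$. It
has pure dimension $d$ or is empty. Define $F$ as in section \ref{sec-prelim},
with $w_0$ in the role of $x_2$, and let $y$ be the value of $1/\zeta$ at the
point of the root leading to $w_1$. Then $(F,y)$ defines a morphism $\phi$ with
$\phi^*\OO(1)=\psi$, where $\psi=\psi_1$. As $y$ has weight one,
$\int_Y\psi^d=p_d$. The positions on the root of all marked branches are
determined by $y$. So, as in lemma \ref{dim}, the maps with a root of degree
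$d_0$ carrying unmarked tails of total degree $d_1$ have an image of dimension
at most $d_0+d_1/2$.

\smallskip
\underline{Step 1: Some nef classes.} Let $\Delta_{i,l}$ be the boundary divisor
where a node separates $x_1$ from $w_i$, with degree $l$ on the side of $w_i$.
For $0\le s\le d$ put
\[ \eta_i(s)=(d-s)\,\psi-\sum_{l>s}(l-s)\,\Delta_{i,l}. \]
The second relation in \eqref{eq-rel} holds for any number of marked points
\cite{LP}. It shows that $\eta_i(0)$ is the pull-back of $-K_X$ by evaluation at
$w_i$, and that $\eta_i(l)$ restricts on $\Delta_{i,l}$ to the pull-back of
$-K_X$ by evaluation at the node. Let $B\subset Y$ be a complete irreducible
curve. The function $s\mapsto\eta_i(s)\cdot B$ is then non-negative at $0$, at
$d$, and at every $l$ with $B\subset\Delta_{i,l}$. Between these values it is
concave. Hence all $\eta_i(s)$ are nef.

Put $\Lambda=(d-e+1)\psi$ and $\eta_i=\eta_i(e-1)$. On $Y$, a node that
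separates $x_1$ from two of the $w_i$ separates it from all of them. So we can
write
\[ \eta_i=\Lambda-E_i-E, \]
where the effective divisor $E_i$ collects the branches containing only $w_i$,
and $E$ collects those containing all the $w_i$. The $d+1$ divisors $E_i$ have
no common point, by degree. Therefore the class $\eta=\Lambda-E$, which equals
$\eta_i+E_i$ for every $i$, is nef as well.

\smallskip
\underline{Step 2: Removing $E$.} Let $\vartheta_i=\sum_{s=0}^{e-1}\Lambda^s
\eta_i^{e-1-s}$, so that $\eta_i^e=\Lambda^e-(E_i+E)\vartheta_i$. Since
$E_i=\eta-\eta_i$, the difference
\[ \prod_{i=1}^k\eta_i^e-\prod_{i=1}^k(\Lambda^e-E_i\vartheta_i) \]
is $E$ times a polynomial of degree $ke-1$ in the nef classes $\Lambda$, $\eta$,
$\eta_i$. Its coefficients depend only on $k$ and $e$. Let $\Pi$ be one of its
monomials.

By the topological recursion relation, $\psi$ is the sum of the boundary
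divisors that separate $x_1$ from all the $w_i$. The class $\psi^{d-ke}$
vanishes on those whose branch has degree larger than $ke$, and the others have
coefficient at most $ke$ in $E$. Moreover $\Lambda-\eta$ and $\Lambda-\eta_i$
are effective on $Y$, so we can replace the factors of $\Pi$ by $\Lambda$ one at
a time. We obtain
\[ 0\le\int_Y\psi^{d-ke}E\,\Pi\le ke\int_Y\psi^{d-ke+1}\Pi
   \le ke\,d^{ke-1}p_d . \]
As $\int_Y\psi^{d-ke}\prod\eta_i^e\ge0$, it follows that
\begin{equation}\label{eq-ie}
  \int_Y\psi^{d-ke}\prod_{i=1}^k(\Lambda^e-E_i\vartheta_i)\ge-O(d^{ke-1}p_d).
\end{equation}

\underline{Step 3: Evaluation.} Let $I\subset\{1,\dots,k\}$ and $j=d-e|I|$. We
claim that
\[ \int_Y\psi^j\prod_{i\in I}E_i\vartheta_i=p_e^{|I|}\,p_j . \]
The image of $\bigcap_{i\in I}E_i$ under $\phi$ has dimension at most $j$. Its
components of dimension $j$ come from the roots of degree $j$ that carry a
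branch of degree $e$ at each point $i\in I$, and no other branches. These
components have total degree $p_j$.

For a general such root, all rational curves of degree at most $e$ through the
attaching points are free. The possible branches form a product of $|I|$ spaces
$M_e$ based at these points. On this product $\Lambda$ is trivial and $\eta_i$
restricts to the cotangent line of the $i$-th branch at the node. So
$\vartheta_i$ restricts to its $(e-1)$-st power. By lemma \ref{dim} only
irreducible branches contribute. The corresponding stable maps are unobstructed,
so they lie in $Y$, and the $E_i$ are reduced and transverse there. The integral
over the fibre is thus $p_e^{|I|}$, which proves the claim. Expanding the
product in \eqref{eq-ie} finishes the proof.
\end{proof}


\section{Proof of the asymptotic formula}\label{sec-proof}

The vanishing statement of the theorem is contained in lemma \ref{dim}. We
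derive the asymptotic formula in three steps.

\smallskip
\underline{Step 1: An asymptotic expansion.} By \eqref{eq-qde} and corollary
\ref{shift}, the series $\sum u_mt^m$ has a finite non-zero radius of
convergence $1/T$. It solves the Fourier-Laplace transform of the quantum
connection on $V$, which is a subquotient of the quantum connection on $H^*(X)$.

Chen's theorem (\cite{Ch} theorem 1.3) says that at its irregular singular point
this connection is formally, and without ramification, a direct sum of regular
singular connections twisted by exponentials $e^{\omega/z}$. It also says that
the regular parts have quasi-unipotent monodromy. Equivalently, the
Fourier-Laplace transform has regular singularities with rational exponents at
the finite points $\omega$ \cite{M}, which correspond to $t=1/\omega$.
Singularity analysis (\cite{FS} chapter VI) therefore gives an asymptotic
expansion
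\[ u_m\sim\sum_{|\omega|=T}\omega^m\,\varphi_\omega(m). \]
The sum is finite. The $\varphi_\omega$ are $V$-valued formal series in
decreasing rational powers of $m$, with coefficients that are polynomials in
$\log m$, and they are not all zero. By the uniqueness of such expansions, each
summand satisfies \eqref{eq-qde}:
\begin{equation}\label{eq-formal}
  \omega\,(1+\delta/m)\,\varphi_\omega(m)=A\,\varphi_\omega(m-1).
\end{equation}

\underline{Step 2: The exponent.} Let $m^{-\nu}\log^im$ be the largest order
that occurs in any $\varphi_\omega$, and write
\[ \varphi_\omega(m)=m^{-\nu}(v_\omega\log^im+v'_\omega\log^{i-1}m+\cdots)
   +\text{lower powers of $m$}, \]
with $v'_\omega=0$ if $i=0$. By \eqref{eq-formal} both $v_\omega$ and
$v'_\omega$ lie in $\ker(A-\omega)$. Eigenvectors of $A$ with different
eigenvalues are linearly independent and orthogonal. By their independence,
$\|u_m\|$ has exact order $T^mm^{-\nu}\log^im$. By corollary \ref{upper} so does
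$c_m$ for $m\in r\mathbb Z$. Proposition \ref{lower} and orthogonality now show
that $(v_\omega,v_\omega)\neq0$ for some $\omega$.

Fix this $\omega$ and drop it from the notation. Pairing \eqref{eq-formal} with
any $w\in\ker(A-\omega)$ gives
$(\varphi(m)-\varphi(m-1)+\delta\varphi(m)/m,\,w)=0$. The two leading terms of
this equation are
\[ ((\delta-\nu)v,w)=0,\qquad i\,(v,w)+((\delta-\nu)v',w)=0 . \]
Since $\delta-\frac n2$ is antisymmetric, the first equation for $w=v$ gives
$\nu=n/2$. The first equation for $w=v'$ then gives $((\delta-\nu)v',v)=0$. So
the second equation for $w=v$ gives $i=0$. We have shown that
\[ c_m=T^mm^{-n/2}\,(y(m)+o(1)),\qquad y(m)=\sum_{|z|=1}y_z\,z^m, \]
where the sum is finite. The almost periodic function $y$ is non-negative, and
it is bounded away from zero on $r\mathbb Z$. In particular its mean $y_1$ is
positive.

\smallskip
\underline{Step 3: The constant.} Let $e\in S$ and $\varepsilon=p_eT^{-e}>0$.
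Multiply the inequality of proposition \ref{inclexcl} by
$d!\,d^{n/2-ke}\,T^{-d}$ and let $d$ tend to infinity. We find that the almost
periodic function
\[ d\mapsto\sum_zy_z\,(1-\varepsilon z^{-e})^k\,z^d \]
has non-negative lower limit, so it is non-negative. Its Fourier coefficients
are thus bounded by its mean:
\[ |y_z|\cdot|1-\varepsilon z^{-e}|^k\le y_1(1-\varepsilon)^k
   \qquad\text{for all $k\ge1$.} \]
In particular $\varepsilon\le1$. If $z^e\ne1$, then
$|1-\varepsilon z^{-e}|>1-\varepsilon$, and letting $k$ grow gives $y_z=0$. This
holds for all $e\in S$, so $y$ has period $r$. The theorem follows with
$\gamma=y(0)$. \hfill$\Box$


\section{Examples}

\begin{example}
For $X=\PP^n$ we have $r=n+1$ and $c_d=d!/((d/r)!)^{r}$ for $d\in r\mathbb N$.
Stirling's formula gives $T=n+1$ and $\gamma=(n+1)^{(n+1)/2}(2\pi)^{-n/2}$. All
moduli spaces are unobstructed here, and proposition \ref{lower} follows
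directly from \eqref{eq-main}.
\end{example}

\begin{example}\label{ex-bundle}
Let $X=\PP(\OO\oplus\OO(m))$ over $\PP^m$, so that $n=m+1$. The lines in the
negative section $E\cong\PP^m$ have degree one. Any two free curves through
$q_1$ and $q_2$ that meet $E$ can be joined by such a line. For total degree $d$
these chains form a family of dimension $d-5$ in $M'_d$, whereas the virtual
dimension is $d-m-2$. For $m\ge4$ the family has excess dimension, and $\phi$ is
generically finite on it. So its contribution cannot be removed by a dimension
count as in lemma \ref{dim}.

For even $m\ge4$ the number $T$ is moreover smaller than the spectral radius of
$A$ \cite{GHIKLS}. The theorem is therefore not a statement about the dominant
eigenvalue of quantum multiplication by $-K_X$.
\end{example}


\end{document}
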